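\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEM}[THM]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}[1]{\textup{\textbf{(#1)}}}

\title{\textbf{The exact H\"older thresholds for strong regularization by Brownian noise along a weak H\"ormander chain}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a chain of differential equations in which a Brownian noise enters the first equation and reaches the others through the drift. Let $\beta_j$ be the H\"older exponent of the drift in the $j$-th variable. Chaudru de Raynal, Honor\'e and Menozzi proved strong well-posedness when $\beta_j>(2j-2)/(2j-1)$. We show that it holds throughout the class if and only if $\beta_j\ge(2j-2)/(2j-1)$ for every $j$. In particular, kinetic equations with a $2/3$-H\"older drift are strongly well-posed, whereas below $2/3$ the unique weak solution need not be strong.

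These thresholds are imposed by the first two equations of the chain: we prove that they can be lowered in all the other equations.
\end{abstract}

\section{Introduction}

\subsection{Statement of the problem}
The purpose of this work is to find how much H\"older regularity the drift needs for the strong well-posedness of the Kolmogorov chain
\begin{equation}\label{SYST}
\begin{aligned}
dX^1_t&=F_1(t,X^1_t,\dots,X^n_t)\,dt+\sigma(t,X^1_t,\dots,X^n_t)\,dW_t,\\
dX^i_t&=F_i(t,X^{i-1}_t,\dots,X^n_t)\,dt,\qquad 2\le i\le n.
\end{aligned}
\end{equation}
Here $W$ is a Brownian motion in $\R^d$ and each block $X^i$ takes values in $\R^d$. The noise passes from one level to the next because the matrices $D_{x_{i-1}}F_i$ are invertible, which is a weak H\"ormander condition.

For $n=1$, a bounded measurable drift is enough, by the theorems of Zvonkin \cite{Zv} and Veretennikov \cite{Ve}. In the kinetic case $n=2$, Chaudru de Raynal \cite{CdR} obtained strong uniqueness when the H\"older exponent in $x_2$ exceeds $2/3$. Wang and Zhang \cite{WZ} reached moduli $r^{2/3}\phi(r)$ with $\phi$ a slowly varying Dini function. When $F_2=x_1$, Fedrizzi \emph{et al.} \cite{FFPV} and Zhang \cite{Zh} treated Bessel potential spaces, the latter with the index $2/3$. None of these classes contains $C^{2/3}$. For general $n$, Chaudru de Raynal, Honor\'e and Menozzi \cite{CHM} proved strong well-posedness when the exponent in $x_j$ is strictly larger than
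\[
\beta_j^\star:=\frac{2j-2}{2j-1}.
\]
They noted that the critical case was open even for $n=2$, and asked whether the thresholds are sharp. The question is not settled by the weak theory, where much smaller exponents suffice \cite{CM}.

We prove strong well-posedness at the critical exponents, and construct counterexamples below each of them. We also determine which equations of the chain are responsible for the thresholds.

\subsection{Notations, assumptions and main results}
\textbf{Some notations.} We write $x=(x_1,\dots,x_n)\in(\R^d)^n$. The derivative in $x_i$ is $D_i$, and $D$ is the full spatial derivative. We set $F=(F_1,\dots,F_n)$ and $a=\sigma\sigma^*$, and let $B:\R^d\to\R^{nd}$ be the embedding onto the first block. The natural dilations of the chain and the associated Gaussian smoothing are
\[
\delta_rx=(rx_1,r^3x_2,\dots,r^{2n-1}x_n),\qquad \Gamma_\rho h(x)=\E\,h(x+\delta_\rho\mathcal N),
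\]
where $\mathcal N$ is standard Gaussian in $\R^{nd}$. We fix $p:=2(n^2d+2)$.

\medskip\noindent\textbf{Assumptions.} In the following conditions $\kappa\ge1$ is a constant, and all bounds are uniform in time.
\begin{trivlist}
\item[\A{ML}] $F$ and $\sigma$ are Borel, $|F(t,0)|\le\kappa$, and $\sigma(t,\cdot)$ is $\kappa$-Lipschitz.
\item[\A{UE}] $\kappa^{-1}I\le a\le\kappa I$.
\item[\A{T$_\beta$}] For $1\le i\le j\le n$ and given $\beta_i^j\in[0,1]$, we have $|F_i(t,x)-F_i(t,x')|\le\kappa|x-x'|^{\beta_i^j}$ whenever $x,x'$ differ only in block $j$ and $0<|x-x'|\le1$.
\item[\A{H}] For $i\ge2$, $F_i$ is differentiable in $x_{i-1}$, and $D_{i-1}F_i$ takes values in a compact convex set $\mathcal E_{i-1}\subset GL_d(\R)$. As a function of $x_{i-1}$, it has a concave modulus of continuity $\varpi$ that does not depend on the other variables.
\end{trivlist}
We write \A{H$_\eta$} for \A{H} with $\varpi(r)=\kappa r^\eta$; we may always take $0<\eta\le1/2$. This is the hypothesis of \cite{CHM}, where the boundedness of $D_{i-1}F_i$ is implicit (see Appendix~C there). Note that $F$ has linear growth, and that $\beta_1^1=0$ requires no continuity of $F_1$ in $x_1$.

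\medskip\noindent\textbf{Main results.} We call \eqref{SYST} \emph{strongly well-posed} if strong existence and pathwise uniqueness hold for every starting point.

\begin{THM}[The critical exponents]\label{MAIN}
Assume \A{ML}, \A{UE}, \A{H} and \A{T$_\beta$} with $\beta_i^j\ge\beta_j^\star$ for all $i\le j$. Then \eqref{SYST} is strongly well-posed.
\end{THM}

\begin{THM}[Counterexamples]\label{COUNTER}
Let $2\le j\le n$ and $1\le i\le j$. Put $d_0=1$ if $i<j$ and $d_0=2$ if $i=j$, and set
\[
H=\min\Big(j-\frac12,\ j-i+2\Big),\qquad \gamma=1-\frac1{2H}.
\]
Let $d\ge d_0$, $\sigma=I$ and $Ax=(0,x_1,\dots,x_{n-1})$. There is a bounded $b$ with values in block $i$ such that $F=Ax+b$ defines a system \eqref{SYST} with the following properties.
\begin{itemize}
\item[(a)] It satisfies \A{ML}, \A{UE} and \A{H$_{1/3}$}. The function $b$ is Lipschitz in $x_l$ for $l\ne j$, and has modulus $Cr^\gamma\log^{4(j-i)+16}(2/r)$, $r\le1$, in $x_j$.
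\item[(b)] Pathwise uniqueness fails for some starting point $x^0$.
\item[(c)] If $i\le2$, then $\gamma=\beta_j^\star$, the system is weakly well-posed, and it has no strong solution from $x^0$.
\end{itemize}
If $d\ge d_0+1$, then $b$ can be chosen independent of time.
\end{THM}

Theorem \ref{MAIN} and the case $i=1$ of Theorem \ref{COUNTER} answer the question of \cite{CHM} in every dimension.

\begin{COR}\label{IFF}
Let $n,d\ge1$ and $\beta_1,\dots,\beta_n\in[0,1]$. All systems \eqref{SYST} satisfying \A{ML}, \A{UE}, \A{H} and \A{T$_\beta$} with $\beta_i^j=\beta_j$ are strongly well-posed if and only if
\[
\beta_j\ge\frac{2j-2}{2j-1}\qquad\text{for every }j.
\]
\end{COR}

One might expect $\beta_j^\star$ to be optimal for each $F_i$ separately. Theorem \ref{COUNTER} shows this for $i\le2$. It is false at all other levels.

\begin{THM}[Below the thresholds from the third level on]\label{BELOW}
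There is $\eps_0=\eps_0(n,d,\eta)>0$ such that \eqref{SYST} is strongly well-posed under \A{ML}, \A{UE}, \A{H$_\eta$} and \A{T$_\beta$} with
\[
\beta_i^j\ge\frac{2j-2}{2j-1}\quad(i\le2),\qquad \beta_i^j\ge\frac{2j-2-\eps_0}{2j-1}\quad(i\ge3).
\]
\end{THM}

\subsection{Related discussions and perspectives}
\textbf{Weak and strong thresholds.} We will use the following case of \cite[Theorem 1]{CM}. Under \A{ML}, \A{UE} and \A{H$_\eta$}, the system is weakly well-posed if $F_1$ is bounded and, for $2\le i\le j$, $F_i$ is uniformly H\"older in $x_j$ with an exponent larger than $(2i-3)/(2j-1)$. Peano type examples show there that these exponents cannot be lowered. Such examples do not detect the strong threshold. Indeed, for $F_2=x_1+b(t,x_2)$ and a decoupled first equation, Lucertini, Menozzi and Pagliarani \cite{LMP} prove pathwise uniqueness for all exponents above $1/3$ when $b$ is of Peano type, and also when $d=1$.

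\medskip\noindent\textbf{Fractional noise and random drifts.} For additive fractional noise of index $H$, strong uniqueness holds above the exponent $1-1/(2H)$; see \cite{CG} for $H<1$ and \cite{Ge} for $H>1$. Hess-Childs and Rowan \cite{HR} recently proved that this is sharp in the plane for $1/2\le H<1$, apart from the endpoint. Their work is the closest to Theorem \ref{COUNTER}. We take from it the idea of drawing the drift at random and separating trajectories by a central limit effect. Their drifts have H\"older exponents below $1/2$. To reach $\beta_j^\star\ge2/3$, we use waves transported by the free flow of the chain.

\medskip\noindent\textbf{A heuristic for the exponents.} Consider a wave of length $\ell$ in $x_j$ and amplitude $\ell^\beta$, whose phase stays nearly constant along a trajectory for a time $\tau=\ell^{1/H}$. In unit time, two solutions at distance $\ell$ receive $1/\tau$ independent kicks of size $\ell^\beta\tau$. The total, $\ell^\beta\tau^{1/2}$, exceeds $\ell$ when $\beta<1-1/(2H)$. A wave in $F_1$ or $F_2$ can follow the free flow, so that only the noise changes its phase, and $H=j-1/2$. A wave in $F_i$, $i\ge3$, cannot depend on $x_{i-2}$, and then $H=j-i+2$.

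\medskip\noindent\textbf{What remains open.} We do not determine the optimal exponent for an individual entry $\beta_i^j$ with $i\ge3$. Theorems \ref{COUNTER} and \ref{BELOW} only enclose it. For instance, when $d\ge2$ and $\eta=1/3$, the threshold for $\beta_3^3$ lies in $[3/4,4/5)$.

\subsection{Proof of the well-posedness results: a Zvonkin transform with a logarithmic loss}
We prove Theorems \ref{MAIN} and \ref{BELOW} together. Put $\beta_j^\eps=(2j-2-\eps)^+/(2j-1)$. Assumption \A{A$_\eps$} consists of \A{ML}, \A{UE}, \A{H} and \A{T$_\beta$}, with $\beta_i^j=\beta_j^\star$ for $i\le2$ and $\beta_i^j=\beta_j^\eps$ for $i\ge3$. When $\eps>0$ it also includes \A{H$_\eta$}. Constants $C$ depend only on the data in these assumptions.

The generator is $L_t=F\cdot D+\frac12a:D_1^2$, and the Zvonkin system is
\begin{equation}\label{ZV}
(\partial_t+L_t)U=-F\ \text{ on }[0,T)\times\R^{nd},\qquad U(T,\cdot)=0.
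\end{equation}
By a solution we mean a distributional solution such that $U$ and $DU$ are continuous. This makes sense because $a$ is Lipschitz in $x$.

\begin{THM}\label{PDE}
There is $\eps_0(n,d,\eta)>0$ with the following property. Assume \A{A$_\eps$} with $\eps=0$ or $0<\eps\le\eps_0$. For $T$ small enough, \eqref{ZV} has a solution such that, for all $t\le T$, $0<\rho\le1/2$ and $R>0$,
\begin{gather}
\|DU\|_\infty\le\tfrac12,\qquad \|DU-\Gamma_\rho DU\|_\infty\le C\rho^{1/2},\label{PDE1}\\
\|D\Gamma_\rho D_1U(t,\cdot)\|_{L^{4p}(\{|x|\le R\})}\le C_R\sqrt{\log(1/\rho)}.\label{PDE2}
\end{gather}
\end{THM}

\begin{PROP}\label{KRY}
In the same setting, let $X$ be any solution of \eqref{SYST}, and let $\tau_R=T\wedge\inf\{t:|X_t|\ge R\}$. For every Borel $h\ge0$,
\begin{equation}\label{KRYLOV}
\E\int_0^{\tau_R}h(t,X_t)\,dt\le C_R\|h\|_{L^p([0,T]\times\R^{nd})}.
\end{equation}
Moreover $d\big(X_t+U(t,X_t)\big)=\Sigma(t,X_t)\,dW_t$ on $[0,T]$, where $\Sigma=(B+D_1U)\sigma$.
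\end{PROP}

The modulus $r\sqrt{\log(1/r)}$ for a diffusion coefficient is a classical sufficient condition for pathwise uniqueness, see e.g.\ \cite{FZ}. Estimate \eqref{PDE2} provides it in an averaged form. To use it, we follow the logarithmic method of Crippa and De Lellis \cite{CDL}, as adapted to SDEs by Champagnat and Jabin \cite{CJ}.

\begin{proof}[Proof of Theorems \ref{MAIN} and \ref{BELOW}]
Replace $F_1$ by its spatial mollification at scale one. The coefficients are then continuous in $x$ with linear growth, so a weak solution exists \cite{SV}. The change in $F_1$ is bounded, and Girsanov's theorem gives a weak solution of \eqref{SYST}. By the Yamada--Watanabe theorem, it remains to prove pathwise uniqueness.

Let $X,Y$ be two solutions with the same noise and with $X_0=Y_0$, possibly random. Let $\tau$ be the minimum of their times $\tau_R$, and put $Z_t=X_t+U(t,X_t)-Y_t-U(t,Y_t)$. By \eqref{PDE1}, $|X_t-Y_t|\le2|Z_t|$.

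Let $\mathcal H_\rho(t,\cdot)$ be the Hardy--Littlewood maximal function of $\mathbf 1_{\{|x|\le3R\}}|D\Gamma_\rho D_1U(t,\cdot)|$. Apply the usual pointwise maximal inequality to the smooth function $\Gamma_\rho D_1U$, and use \eqref{PDE1}. For $|x|,|y|\le R$ we get
\begin{equation}\label{MAXI}
|\Sigma(t,x)-\Sigma(t,y)|\le C\rho^{1/2}+C|x-y|\big(1+\mathcal H_\rho(t,x)+\mathcal H_\rho(t,y)\big).
\end{equation}
By \eqref{KRYLOV}, \eqref{PDE2} and the maximal theorem, $\E\int_0^\tau\mathcal H_\rho^4(t,X_t)\,dt\le C_R\log^2(1/\rho)$, and the same holds for $Y$. It\^o's formula gives
\[
\E\log\Big(1+\frac{|Z_{t\wedge\tau}|^2}\rho\Big)\le\E\int_0^\tau\frac{|\Sigma(s,X_s)-\Sigma(s,Y_s)|^2}{\rho+|Z_s|^2}\,ds .
\]
Fix $\lambda>0$. The integrand vanishes when $Z_s=0$. It is at most $C\lambda^{-2}$ when $|Z_s|\ge\lambda$, since $\Sigma$ is bounded. On the remaining set we use \eqref{MAXI} and the Cauchy--Schwarz inequality. The right-hand side is therefore at most
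\[
C\lambda^{-2}+C_R\log(1/\rho)\,m(\lambda)^{1/2},\qquad m(\lambda):=\E\int_0^\tau\mathbf 1_{\{0<|Z_s|<\lambda\}}\,ds.
\]
Divide by $\log(1/\rho)$ and let $\rho\to0$. Fatou's lemma yields $\P(Z_{t\wedge\tau}\ne0)\le C_R\,m(\lambda)^{1/2}$, and $m(\lambda)\to0$ as $\lambda\to0$ by dominated convergence. Letting $R\to\infty$ gives $X=Y$ on $[0,T]$. The assumptions are uniform in time, so the argument can be repeated on $[T,2T]$, and so on.
\end{proof}

\subsection{Regularization properties of the underlying PDE: strategy of the proof}
As in \cite{CHM}, we freeze the coefficients along the forward flow and expand around the Gaussian proxy of \cite{DM}. We also borrow from \cite{CHM} the exchange of derivatives in the degenerate terms. We do not estimate $DD_1U$ pointwise. Instead we estimate $DU$ one scale at a time, in the spirit of the Littlewood--Paley approach of \cite{HWZ}. Section \ref{SEC2} shows in this way that, when $\eps=0$, each dyadic scale makes a bounded contribution to $DD_1U$.

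Section \ref{SEC3} shows that these $\log(1/\rho)$ contributions add up like orthogonal terms, as they do for Bloch functions in Makarov's work \cite{Ma}. When $\eps>0$, a velocity averaging argument compensates for the missing regularity. Section \ref{SEC4} contains the counterexamples and is independent of the rest. The proofs of Theorem \ref{PDE} and Proposition \ref{KRY} are completed in Appendix \ref{APPA}.

\section{Perturbation techniques for the PDE}\label{SEC2}
In this section and the next, we assume \A{A$_\eps$} with
\[
0\le\eps\le\nu/2,\qquad \nu:=\frac1{10n},\qquad T\le\frac12,
\]
and we put $\omega(r)=\varpi(r)+r^{1/2}$. We consider the scalar problem
\begin{equation}\label{SCAL}
(\partial_t+L_t)u=-f,\qquad u(T,\cdot)=0,
\end{equation}
with $f(\cdot,0)$ bounded. We suppose that $F,a,f$ are smooth in $x$, with bounded derivatives of every positive order. The Feynman--Kac formula then gives a solution $u$ with the same property. No constant will depend on this extra smoothness.

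Let $[f]$ be the least constant such that $|f(t,x)-f(t,x')|\le[f]\,|x-x'|^{\beta_m^\eps}$ whenever $x,x'$ differ only in one block $m$ and $0<|x-x'|\le1$. Every coordinate $f$ of $F$ has $[f]\le C$.

A multi-index $\mu=(\mu_1,\dots,\mu_n)$ has length $|\mu|$ and weight $\|\mu\|=\sum_i(2i-1)|\mu_i|$. For $\alpha\in[1/2,3/2]$ and $h$ bounded and continuous, set
\[
\|h\|_\alpha=\|h\|_\infty+\sup\big\{\rho^{\|\mu\|-\alpha}\|D^\mu\Gamma_\rho h\|_\infty:\ 0<\rho\le\tfrac12,\ |\mu|\le2\le\|\mu\|\big\}.
\]

\begin{PROP}[A priori bounds]\label{APRIORI}
If $T$ is small enough, depending only on the data in \A{A$_\eps$}, then
\begin{equation}\label{AP1}
\|Du\|_\infty\le CT^{1/4}[f],\qquad \sup_t\|Du(t,\cdot)\|_{1-\eps}\le C[f].
\end{equation}
If moreover $F_1=0$ and $f$ is bounded, then
\begin{equation}\label{AP2}
\|u\|_\infty+\|D_1u\|_\infty\le C\|f\|_{L^p([0,T]\times\R^{nd})}.
\end{equation}
\end{PROP}

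\subsection{Gaussian proxy and associated controls}
We need two elementary lemmas, which are proved in Appendix \ref{APPB}. The first rests on the identity
\begin{equation}\label{HEAT}
\rho\,\partial_\rho\Gamma_\rho h=\mathcal L_\rho\Gamma_\rho h,\qquad \mathcal L_\rho:=\sum_{i=1}^n(2i-1)\rho^{4i-2}\Delta_{x_i}.
\end{equation}

\begin{LEM}\label{HOLD}
We have $\|h-\Gamma_\rho h\|_\infty\le C\rho^\alpha\|h\|_\alpha$ for $\rho\le1/2$. For $i\ge2$, the $C^{\alpha/(2i-1)}$ norm of $h$ in $x_i$ is at most $C\|h\|_\alpha$. For non-integer $\alpha'\in(0,\alpha)$, its $C^{\alpha'}$ norm in $x_1$ is at most $C_{\alpha'}\|h\|_\alpha$.
\end{LEM}

Call a measurable family $(A_s)$ of $nd\times nd$ matrices \emph{admissible} if its $(i,i-1)$ block lies in $\mathcal E_{i-1}$ for $2\le i\le n$ and all other blocks vanish.

\begin{LEM}\label{SUB}
Let $(A_s)$ be admissible, and let $\dot\xi=-A_s^*\xi$ with $\xi(0)\ne0$. With $c_n=3^{1-n}$, we have for all $\lambda>0$
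\[
\big|\{s\in[0,1]:|\xi_1(s)|\le\lambda|\xi(0)|\}\big|\le C\lambda^{c_n}.
\]
\end{LEM}

\noindent\textbf{Linearization of the dynamics.} Fix $t\le T$, $x_0\in\R^{nd}$ and $0<\rho\le1/2$. Let $\dot\theta_s=F(s,\theta_s)$ with $\theta_t=x_0$. Let $A_s$ be the admissible family with blocks $D_{i-1}F_i(s,\theta_s)$, and let $R_{s,t}$ be its resolvent. Put
\[
G(s,y)=F(s,\theta_s+y)-F(s,\theta_s)-A_sy,\qquad v_s=Du(s,\theta_s).
\]
The function $\tilde u(s,y)=u(s,\theta_s+y)$ solves $\big(\partial_s+A_sy\cdot D+\frac12a(s,\theta_s):D_1^2\big)\tilde u=-g_s$, where
\begin{align}
g_s(y)&=f(s,\theta_s+y)+v_s\cdot G(s,y)+g'_s(y),\label{DECOMP}\\
g'_s(y)&=G(s,y)\cdot\big(D\tilde u(s,y)-v_s\big)+\tfrac12\big(a(s,\theta_s+y)-a(s,\theta_s)\big):D_1^2\tilde u(s,y).\notag
\end{align}
Duhamel's formula, followed by $\Gamma_\rho$, gives
\begin{equation}\label{DUH}
\Gamma_\rho u(t,x_0+y)=\int_t^TP_sg_s(y)\,ds,\qquad P_sg(y):=\E\,g(R_{s,t}y+K_s^{1/2}\mathcal N),
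\end{equation}
with
\[
K_s=R_{s,t}\delta_\rho^2R_{s,t}^*+\int_t^sR_{s,s'}Ba(s',\theta_{s'})B^*R_{s,s'}^*\,ds'.
\]

\noindent\textbf{Scaling.} From now on $r=\sqrt{\rho^2+s-t}<1$. The matrix $\hat R=\delta_r^{-1}R_{s,t}\delta_r$ is bounded and block lower triangular with identity diagonal, so its inverse is bounded too. Moreover
\[
\delta_r^{-1}K_s\delta_r^{-1}=\hat R\,\delta_{\rho/r}^2\hat R^*+\delta_{\sqrt{s-t}/r}\,\hat K\,\delta_{\sqrt{s-t}/r},
\]
where $\hat K$ is the covariance at time one of a linear system of the same type. Lemma \ref{SUB} implies $\int_0^1|\xi_1|^2\ge C^{-1}|\xi(1)|^2$, hence $C^{-1}I\le\hat K\le CI$. This is the good scaling property of \cite{DM}. One of $\rho/r$ and $\sqrt{s-t}/r$ is at least $1/\sqrt2$. Therefore $C^{-1}I\le\delta_r^{-1}K_s\delta_r^{-1}\le CI$.

We call \emph{kernel centred at $z^0$} a translate by $z^0$ of a function in a bounded subset of the Schwartz class, this subset depending only on the data. Define
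\[
\I_m(\phi,g)=r^{-(2m-1)}\int D_m\phi(z)\,g(\delta_rz)\,dz.
\]
We differentiate the Gaussian density in \eqref{DUH} and use that $\hat R$ is lower triangular. For $|\mu|\le2$, this gives a kernel $\phi$ centred at $\hat R\delta_r^{-1}y$ such that
\begin{equation}\label{DER}
D^\mu P_sg(y)=r^{-\|\mu\|}\int\phi(z)g(\delta_rz)\,dz,\qquad
|D_jD^\mu P_sg(y)|\le Cr^{-\|\mu\|}\sum_{m\ge j}|\I_m(\phi,g)|.
\end{equation}
In $\I_m$ we may subtract from $g(\delta_rz)$ its value at $z_m=z_m^0$. Hence, uniformly in the centre of $\phi$,
\begin{equation}\label{SOURCE}
|\I_m(\phi,f(s,\theta_s+\cdot))|\le C[f]\,r^{-1-\eps},\qquad |\I_m(\phi,G(s,\cdot))|\le Cr^{-1-\eps}.
\end{equation}

\subsection{Control of the remainder}
\begin{LEM}\label{REM}
Let $M=\sup_s\|Du(s,\cdot)\|_{1-\eps}$. There is an absolute constant $k_0\ge1$ such that, for every $m$ and every kernel $\phi$ centred at $z^0$,
\[
|\I_m(\phi,g'_s)|\le C(1+|z^0|)^{k_0}M\,r^{-1-\eps}\omega(r).
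\]
\end{LEM}

\begin{proof}
A partition of unity and Fourier series expand $\phi$ into products $\prod_k\psi_k(z_k)$, with each $\psi_k$ supported in a unit cube and $\|\psi_k\|_{C^2}\le1$. The coefficients are summable against any power of the distance from the support to $z^0$. It is thus enough to treat one such product, whose centre we again call $z^0$. We normalize $M=1$. All norms below are taken on the product of the cubes, and $\lesssim$ hides a constant times a fixed power of $1+|z^0|$.

We will use Young's inequality \cite{Yo}, applied on lines. If $\beta,\gamma\in(0,1)$ satisfy $\beta+\gamma>1$, $h_1$ is supported in a unit cube and $h_2$ is smooth, then
\begin{equation}\label{YOUNG}
\Big|\int h_1\,\partial h_2\Big|\le C\|h_1\|_{C^\beta}[h_2]_{C^\gamma}.
\end{equation}

Set
\[
w(z)=Du(s,\theta_s+\delta_rz)-v_s,\quad \hat G(z)=G(s,\delta_rz),\quad \hat a(z)=\frac{a(s,\theta_s+\delta_rz)-a(s,\theta_s)}{2r}.
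\]
Then $g'_s(\delta_rz)=\sum_i\hat G_i\cdot w_i+\hat a:D_1w_1$. Write $[\cdot]_{i,\gamma}$ and $\|\cdot\|_{i,\gamma}$ for the $C^\gamma$ seminorm and norm in $z_i$, uniformly in the other variables. Lemma \ref{HOLD} and \A{A$_\eps$} give
\begin{gather}
|w|+[w]_{1,1-\nu}\lesssim r^{1-\nu},\qquad [w]_{i,(1-\eps)/(2i-1)}\lesssim r^{1-\eps}\quad(i\ge2),\label{BW}\\
|\hat G_1|\lesssim1,\qquad |\hat G_i|\lesssim r^{2i-3}\omega(r)\quad(i\ge2),\qquad [\hat G_i]_{m,\beta_m^\eps}\lesssim r^{2m-2-\eps}\quad(m\ge\max(i,2)),\label{BG}\\
|\hat a|\lesssim1,\qquad |D_m\hat a|\lesssim r^{2m-2}.\label{BA}
\end{gather}
The second bound in \eqref{BG} combines Taylor's formula in $x_{i-1}$ with \A{T$_\beta$} in the later variables. Since $\omega(r)\ge r^{1/2}$, every contribution $\lesssim r^{-1/2-\eps}$ to $\I_m$ is acceptable.

\smallskip\emph{Drift terms with $i\ge m$.} If $i>m$ or $i=m=1$, then $|\hat G_i|\lesssim r^{2m-2}$, and the contribution is $\lesssim r^{-\nu}$. In all other cases $i\le m$ and $m\ge2$. Let $\bar G_i$ be $\hat G_i$ with $z_m$ frozen at $z_m^0$. By \eqref{BW} and \eqref{BG}, replacing $\hat G_i$ by $\bar G_i$ costs $\lesssim r^{-\eps-\nu}$. If $i=m$, we may then subtract from $w_m$ its value at $z_m=z_m^0$. The contribution is
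\[
\lesssim r^{-(2m-1)}\,r^{2m-3}\omega(r)\,r^{1-\eps}=r^{-1-\eps}\omega(r).
\]

\emph{Drift terms with $i<m$.} Let $z'$ denote the variables other than $z_m$. Put $\phi'=\prod_{k\ne m}\psi_k$ and $\bar w(z')=\int\psi_mw_m\,dz_m$. The symmetry of $D^2u$ reads $D_iw_m=r^{2i-2m}(D_mw_i)^*$. Integrating by parts in $z_m$, we get
\begin{equation}\label{SWAP}
D_i\bar w=-r^{2i-2m}\int D\psi_m\otimes w_i\,dz_m .
\end{equation}
The contribution of $\bar G_i$ therefore equals
\begin{equation}\label{TERM}
-r^{-(2i-1)}\int\phi'\,(\bar G_i\cdot D_i)\bar w\,dz'.
\end{equation}
Let $\gamma=(1-\nu)/(2i-1)$. By \eqref{BW}, $\|\bar w\|_{i,\gamma}\lesssim r^{1-\nu}$, and by \eqref{SWAP}, $\|\bar w\|_{i,1+\gamma}\lesssim r^{1-\nu-2n}$. Interpolation gives
\begin{equation}\label{INTERP}
\|\bar w\|_{i,\gamma+2\nu}\lesssim r^{1-\nu-4n\nu}\le r^{1/2}.
\end{equation}
For $i=1$ we have $\gamma+2\nu>1$. Thus $|D_1\bar w|\lesssim r^{1/2}$, and \eqref{TERM} is $\lesssim r^{-1/2}$.

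For $i\ge2$, split $\bar G_i$ into its value at $z_i=z_i^0$ and the rest. In the first part, subtract from $\bar w$ its value at $z_i=z_i^0$ and integrate by parts in $z_i$. As in the case $i=m$, this gives $\lesssim r^{-1-\eps}\omega(r)$. The second part has $\|\cdot\|_{i,\beta_i^\eps}$ norm $\lesssim r^{2i-2-\eps}$, and
\[
\beta_i^\eps+\gamma+2\nu=1+2\nu-\frac{\eps+\nu}{2i-1}>1.
\]
By \eqref{YOUNG} and \eqref{INTERP}, it contributes $\lesssim r^{-1/2-\eps}$.

\smallskip\emph{Diffusion term.} If $m=1$, one integration by parts in $z_1$ gives $\lesssim r^{-\nu}$. If $m\ge2$, let $\bar a$ be $\hat a$ with $z_m$ frozen at $z_m^0$. By \eqref{SWAP}, the contribution of $\bar a$ is $-r^{-1}\int\phi'\,\bar a:D_1^2\bar w\,dz'$. One integration by parts and $|D_1\bar w|\lesssim r^{1/2}$ show that this is $\lesssim r^{-1/2}$. Finally, interpolation in \eqref{BA} gives $\|\hat a-\bar a\|_{1,2\nu}\lesssim r^{2m-2-4n\nu}$. By \eqref{YOUNG} with exponents $2\nu$ and $1-\nu$, the contribution of $\hat a-\bar a$ is $\lesssim r^{-\nu-4n\nu}\le r^{-1/2}$.
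\end{proof}

\subsection{Control of the sensitivities: proof of Proposition \ref{APRIORI}}
For $\|\mu\|\ge2$ and $\alpha\le3/2$, we have
\begin{equation}\label{TIME}
\int_t^Tr^{\alpha-2-\|\mu\|}\,ds\le C\rho^{\alpha-\|\mu\|},\qquad
\int_t^Tr^{\alpha-2-\|\mu\|}\omega(r)\,ds\le C\omega(\sqrt T)\rho^{\alpha-\|\mu\|}.
\end{equation}
If $\rho\le\sqrt T$, the second bound follows from the first. If $\rho>\sqrt T$, it follows from $T\rho^{-2}\omega(2\rho)\le2\omega(\sqrt T)$, which holds by concavity.

Take $y=0$ in \eqref{DUH}. By \eqref{DER}, \eqref{SOURCE} and Lemma \ref{REM},
\[
|D^\mu\Gamma_\rho Du(t,x_0)|\le C\int_t^Tr^{-1-\eps-\|\mu\|}\big([f]+\|Du\|_\infty+\omega(r)M\big)\,ds .
\]
With $\mu=0$ and $\rho\to0$, this gives $\|Du\|_\infty\le CT^{1/4}([f]+M)$. Then \eqref{TIME} with $\alpha=1-\eps$ gives
\[
M\le C[f]+C\big(T^{1/4}+\omega(\sqrt T)\big)M.
\]
Since $M$ is finite, \eqref{AP1} follows for small $T$.

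Now let $F_1=0$, let $f$ be bounded, and put $M'=\sup_s\|u(s,\cdot)\|_{3/2}<\infty$. We use the first identity of \eqref{DER} at $y=0$. With $\hat u(z)=u(s,\theta_s+\delta_rz)$, we have
\[
g_s(\delta_rz)=f(s,\theta_s+\delta_rz)+\sum_{i\ge2}r^{-(2i-1)}\hat G_i\cdot D_i\hat u+r^{-1}\hat a:D_1^2\hat u .
\]
Integrate this against the kernel $\phi$. The first term gives at most $Cr^{-n^2d/p}\|f(s,\cdot)\|_{L^p}$. For the others, reduce $\phi$ to products as before. By \eqref{BG} and Lemma \ref{HOLD},
\[
\|\hat G_i\|_{i,\beta_i^\eps}\lesssim r^{2i-3}\omega(r),\qquad [\hat u]_{i,3/(4i-2)}\lesssim r^{3/2}M',\qquad |D_1\hat u|\lesssim rM'.
\]
Here $\beta_i^\eps+3/(4i-2)>1$. By \eqref{YOUNG} for the drift terms, and one integration by parts for the diffusion term, their total is at most $Cr^{-1/2}\omega(r)M'$.

We integrate in time, using \eqref{TIME} with $\alpha=3/2$, and H\"older's inequality with $(n^2d+2)/p=1/2$ for the source. Including the case $\mu=0$, we obtain $M'\le C\|f\|_{L^p}+C\omega(\sqrt T)M'$. For small $T$, Lemma \ref{HOLD} now gives \eqref{AP2}.\qed

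\section{Estimates in Lebesgue norm}\label{SEC3}
Let $f$ be a coordinate of $F$, and let $T$ be as in Proposition \ref{APRIORI}, so that $M\le C$. Fix $t$ and $j$, and let $q_\rho$ be an entry of $D_1D_j\Gamma_\rho u(t,\cdot)$. We use the weight $\chi(x)=\exp(-\sqrt{1+|x|^2})$.

\begin{PROP}\label{LOG}
There is $\eps_0(n,d,\eta)>0$ such that, if $\eps=0$ or $0<\eps\le\eps_0$, then
$\|q_\rho\|_{L^{4p}(\chi dx)}\le C\sqrt{\log(1/\rho)}$ for $0<\rho\le1/2$.
\end{PROP}

\subsection{Summation over scales}
Put $S_\rho=\sum_k\rho^{2k-1}|D_kq_\rho|$. We claim that it is enough to prove
\begin{equation}\label{SQUARE}
\|S_\rho\|_{L^{4p}(\chi dx)}\le C,\qquad 0<\rho\le1/2 .
\end{equation}
Indeed, \eqref{HEAT} gives $-\rho\,\partial_\rho(q_\rho^{4p})\le-\mathcal L_\rho(q_\rho^{4p})+Cq_\rho^{4p-2}S_\rho^2$, and $|\mathcal L_\rho\chi|\le C\rho^2\chi$. Integrate against $\chi$ and apply H\"older's inequality. The function $J(\rho)=(1+\int q_\rho^{4p}\chi)^{1/(2p)}$ then satisfies
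\[
-\rho J'(\rho)\le C\rho^2J(\rho)+C\|S_\rho\|^2_{L^{4p}(\chi dx)} .
\]
Also $J(1/2)\le C$, because $Du$ is bounded. Under \eqref{SQUARE}, Gr\"onwall's lemma gives $J(\rho)\le C\log(1/\rho)$, which proves the claim.

When $\eps=0$, the definition of $\|\cdot\|_1$ gives $S_\rho\le CM$. This proves Proposition \ref{LOG} in the case needed for Theorem \ref{MAIN}.

\subsection{Velocity averaging at the levels $i\ge3$}
Let now $n\ge3$ and $\eps>0$. We exploit the fact that $F_3,\dots,F_n$ do not depend on $x_1$. The next lemma follows the Fourier argument for velocity averages of Golse, Lions, Perthame and Sentis \cite{GLPS}.

\begin{LEM}\label{AVER}
Let $(R_\tau)_{\tau\ge0}$ be the resolvent of an admissible family, with $R_0=I$. Let $(V_\tau)$ be a measurable family of $C^1$ functions on $\R^{nd}$ with $|V_\tau|\le1$ and $|DV_\tau|\le(1+\tau)^{-3/2}$. Suppose that $V_\tau$ is invariant under translations by $R_\tau^{-1}B\R^d$. Then, for $\Lambda\ge1$,
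\[
\Lambda^{-nd}\int_{|y|\le\Lambda}\Big|\int_0^\infty DV_\tau(y)\,d\tau\Big|^2dy\le C\Lambda^{-c_n/4}.
\]
\end{LEM}

\begin{proof}
Let $N=\lceil\Lambda^{c_n/4}\rceil$. The times $\tau>N$ contribute at most $C/N$. Take a Schwartz function $\psi$ with $|\psi|\ge1$ on the unit ball and with Fourier transform supported in that ball. Put $\psi_\Lambda=\psi(\cdot/\Lambda)$.

For a frequency $\xi$, the curve $\xi(\tau)=(R_\tau^{-1})^*\xi$ solves the equation of Lemma \ref{SUB}. By the invariance, the spectrum of $V_\tau$ lies in $\{\xi:\xi_1(\tau)=0\}$. For $\tau\le N$ we have $|R_\tau^{\pm1}|\le CN^n$. So $\xi$ can belong to the spectrum of $\psi_\Lambda V_\tau$, $\tau\le N$, only if $\tau$ lies in
\[
\mathcal T_\xi=\{\tau\le N:|\xi_1(\tau)|\le CN^n/\Lambda\}.
\]
Apply Lemma \ref{SUB} on each unit interval. Since $2nc_n\le1$,
\[
|\mathcal T_\xi|\le CN\Big(\frac{N^{2n}}{\Lambda|\xi|}\Big)^{c_n}\le CN^2(\Lambda|\xi|)^{-c_n}.
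\]
Plancherel's theorem, the Cauchy--Schwarz inequality on $\mathcal T_\xi$ and $|\xi|^{2-c_n}\le1+|\xi|^2$ give
\[
\Big\|D\int_0^N\psi_\Lambda V_\tau\,d\tau\Big\|_{L^2}^2\le CN^2\Lambda^{-c_n}\int_0^N\|\psi_\Lambda V_\tau\|_{H^1}^2\,d\tau\le CN^3\Lambda^{nd-c_n}.
\]
The term in which $D$ falls on $\psi_\Lambda$ has squared norm at most $CN^2\Lambda^{nd-2}$. The lemma follows from the choice of $N$.
\end{proof}

\begin{proof}[Proof of \eqref{SQUARE} for $\eps>0$]
Put
\[
\eps_0=\min\Big(\frac\nu2,\ \frac{c_n\eta}{32k_0p}\Big),\qquad \Lambda=\rho^{-\eta/(2k_0)}.
\]
Fix $x_0$ and rewrite \eqref{DECOMP} as $g_s=g_s^0+g_s^1+g_s'$. The part $g_s^1$ is a linear combination, with bounded coefficients, of the coordinates of $F_i(s,\theta_s+\cdot)$ for $i\ge3$. The part $g_s^0$ is such a combination for $i\le2$, plus an affine function with bounded slope. The proof of \eqref{SOURCE} gives, for every kernel,
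\[
|\I_m(\phi,g_s^0)|\le Cr^{-1},\qquad |\I_m(\phi,g_s^1)|\le C\rho^{-\eps}r^{-1}.
\]

Write $s=t+\rho^2\tau$, so that $r=\rho\sqrt{1+\tau}$. By \eqref{DUH},
\[
q_\rho(x_0+\delta_\rho y)=\int_0^\infty(V^0_\tau+V^1_\tau+V'_\tau)(y)\,d\tau .
\]
Here $V_\tau^0(y)$ is the relevant entry of $\rho^2(D_1D_jP_sg^0_s)(\delta_\rho y)$ for $s\le T$, and is zero afterwards. The other two terms are defined in the same way. The norm of the $y$-gradient of the left-hand side is comparable to $S_\rho(x_0+\delta_\rho y)$. By \eqref{DER}, for all $y$,
\[
|DV^0_\tau|\le C(1+\tau)^{-3/2},\qquad |V^1_\tau|\le C\rho^{-\eps},\qquad |DV^1_\tau|\le C\rho^{-\eps}(1+\tau)^{-3/2}.
\]
For $|y|\le\Lambda$, the kernels in \eqref{DER} are centred within distance $C\Lambda$ of the origin. Since $\omega(r)\le Cr^\eta$ and $2\eps\le\eta\le1/2$, Lemma \ref{REM} gives
\[
\int_0^\infty|DV'_\tau(y)|\,d\tau\le C\Lambda^{k_0}\rho^{\eta-\eps}\int_0^\infty(1+\tau)^{-5/4}\,d\tau\le C .
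\]

The function $g_s^1$ does not depend on the first block. Hence $V_\tau^1$ has the invariance required in Lemma \ref{AVER}, with $R_\tau=\delta_\rho^{-1}R_{t+\rho^2\tau,t}\delta_\rho$. This is the resolvent of $\tau\mapsto A_{t+\rho^2\tau}$, which we extend admissibly beyond time $T$. Combining that lemma with the uniform bound on $\int DV_\tau^1\,d\tau$, we get
\[
\Lambda^{-nd}\int_{|y|\le\Lambda}S_\rho^{4p}(x_0+\delta_\rho y)\,dy\le C+C\rho^{-4p\eps}\Lambda^{-c_n/4}\le C .
\]
In this integral $|\delta_\rho y|\le\rho\Lambda\le1$. Integrating against $\chi(x_0)\,dx_0$ therefore gives \eqref{SQUARE}.
\end{proof}

\section{Counterexamples: proof of Theorem \ref{COUNTER}}\label{SEC4}
The notation of this section is independent of Sections \ref{SEC2} and \ref{SEC3}. Put $q=j-i$ and $i'=\max(i-1,1)$. The drift $b$ will depend only on $t$ and $x_{i'},\dots,x_j$. The other blocks start from zero and are obtained by integration, so we drop them from the notation. The system becomes
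\begin{equation}\label{RED}
dX_t=\big(AX_t+b(t,X_t)\big)\,dt+dN_t,
\end{equation}
where $N$ takes values in block $i'$. If $i\le2$, then $N=W$ and $H-j+i'=1/2$. If $i\ge3$, then $N$ is the $(i-2)$-fold time integral of $W$ and $H-j+i'=1$. Below, $m\ge m_0$ is an integer, $m_0$ is large, and no constant depends on $m$ or $m_0$.

\subsection{Construction of the drift}
\textbf{Directions.} Denote by $x_l^1,\dots,x_l^d$ the coordinates of $x_l$. If $q\ge1$, let $\iota_m=1$ for all $m$. If $q=0$, let $\iota_m$ be $1$ for odd $m$ and $2$ for even $m$. Let $e_m$ be the unit vector of the coordinate $x_i^{\iota_m}$, and let $\pi_m(x)=x_j^{\iota_{m+1}}$. Then
\begin{equation}\label{FEED}
\pi_m(e^{sA}e_m)=s^q/q!\quad\text{if }q\ge1,\qquad \pi_m(e^{sA}e_m)=0\quad\text{if }q=0 .
\end{equation}

\noindent\textbf{The clock.} For the time-dependent example, take $c(t,x)=t$ and $x^0=0$. For the autonomous example, where $d\ge d_0+1$, take $c(t,x)=x_j^d$. In that case $x^0$ has $x_{j-1}^d=1$ and all other coordinates zero. The drift $b$ will not affect the coordinates $x_l^d$ in the autonomous example.

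\medskip\noindent\textbf{Scales.} \emph{Stage} $m$ is the interval $[\frac1{m+1},\frac1m)$ of clock values, so stage $m+1$ precedes stage $m$. Cut it into $m^6$ equal \emph{windows}. Cut each window into $2^m$ equal \emph{cells}, of length $\tau\asymp m^{-8}2^{-m}$. Set
\[
\ell=m^7\tau^H,\qquad \lambda_m=m^{4q+7}\ell,\qquad \varsigma=m^2\lambda_m,\qquad
\mathsf a=\frac{\varsigma}{2^{m/2}\tau}\asymp m^{4q+13}\ell\,\tau^{-1/2}.
\]
Note that $\lambda_{m-1}\le C\lambda_m$.

\medskip\noindent\textbf{Phases.} To a cell $[\bar c,\bar c+\tau)$ of stage $m$ we attach the phase
\[
\varphi(t,x)=\pi_m(e^{-sA}x),\qquad |x-x^0|\le\tfrac12,\quad |c(t,x)-\bar c|\le4\tau .
\]
Here $s=t-\bar c$ in the time-dependent example. In the autonomous example, $s=s(x)$ is the root near zero of $(e^{-sA}x)_j^d=\bar c$. The $s$-derivative of the left-hand side is at most $-1/4$ for small $s$. By the implicit function theorem, $|s|\le C\tau$, and $D_ls$ is $s^{j-l}$ times a smooth function of $(s,x)$ with bounded derivatives. In both cases $\varphi$ is constant along the free flow $\dot x=Ax$, and
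\begin{equation}\label{PHASE}
|D_l\varphi|\le C\tau^{j-l}\quad(i'\le l\le j),\qquad |D_{i'}^2\varphi|\le C\tau^{j-i'} .
\end{equation}

\noindent\textbf{The random drift.} Fix a smooth cutoff $0\le\psi\le1$, equal to one on $\{|x-x^0|\le1/4\}$ and supported in $\{|x-x^0|<1/2\}$. Fix also a nonzero $\chi\in C_c^\infty(0,1)$ with $0\le\chi\le1$. In each stage, select one window uniformly at random. For each cell of this window, draw $\xi$ uniformly in $[0,1]$ and $\vartheta$ uniformly in $[0,2\pi]$. All choices are independent, and $\Q$ denotes their law. Let $b$ be the sum, over all these cells, of
\begin{equation}\label{WAVE}
\mathsf a\,\psi(x)\,\chi\Big(\frac{c(t,x)-\bar c}\tau\Big)\cos\Big(\frac{\xi\varphi(t,x)}\ell+\vartheta\Big)e_m .
\end{equation}

We check (a) for every realization. The terms \eqref{WAVE} have disjoint supports, and the clock does not depend on $x_l$ for $l<j$. By \eqref{PHASE}, on stage $m$,
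\[
|D_lb|\le Cm^{4q+13}\tau^{1/2}\quad(l<j),\qquad |D_{i'}^2b|\le Cm^{4q+13}\tau^{-1/2}.
\]
For large $m_0$ we thus have $|b|\le1$ and $|D_lb|\le1/2$ for $l<j$. By interpolation, $D_{i'}b$ is uniformly $1/3$-H\"older in $x_{i'}$. This gives \A{H$_{1/3}$}, with each $\mathcal E_l$ the closed ball of radius $1/2$ around the identity.

In the variable $x_j$, a term \eqref{WAVE} has modulus $C\mathsf a\min(1,r/\ell)$, and $\mathsf a\le C\ell^\gamma\log^{4q+16}(1/\ell)$. This modulus is at most $Cr^\gamma\log^{4q+16}(2/r)$ for $r\le1$. At most two terms contribute to any increment, so (a) holds.

\subsection{Separation during one stage}
Let $b^M$ be the sum of the terms of the stages $m_0\le m\le M$. It is Lipschitz in $x$. Let $X=X^M$ and $Y=Y^M$ solve \eqref{RED} with drift $b^M$, starting from $x^0$ and $x^0+\lambda_Me_{M+1}$ respectively. Put $Z=X-Y$. The blocks of $Z$ of index less than $i$ vanish.

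Let $\Omega_0$ be the event that $|W_t-W_s|^2\le4d\,|t-s|\log(1/|t-s|)$ for all distinct $s,t\le2/m_0$. By L\'evy's modulus of continuity, $\P(\Omega_0)\ge1/2$ for large $m_0$. In this subsection we fix a path in $\Omega_0$, so that the only randomness is that of $\Q$.

For large $m_0$, both solutions stay within distance $1/4$ of $x^0$ on $[0,2/m_0]$. They have the same clock. This clock does not depend on the random choices, and its speed lies in $[3/4,5/4]$. Thus stages, windows and cells correspond to deterministic subintervals of $[0,2/m_0]$ of comparable lengths. On a cell, the oscillation of $N$ is at most $Cm\tau^{H-j+i'}$.

\begin{LEM}\label{STAGE}
Let $m_0\le m\le M$. Condition on the earlier stages, and suppose that $|\langle e_{m+1},Z\rangle|\ge\lambda_m$ at the start of stage $m$. Then, with probability at least $1-Cm^{-2}$, we have $|\langle e_m,Z\rangle|\ge\lambda_{m-1}$ at its end.
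\end{LEM}

\begin{proof}
\emph{Choice of the window.} Let $t_*$ be the starting time of the stage. The polynomial $P(t)=\pi_m(e^{(t-t_*)A}Z_{t_*})$ has degree $q$ and leading coefficient $\langle e_{m+1},Z_{t_*}\rangle/q!$. At most $Cm^4$ windows come within time $m^{-4}$ of the real part of one of its roots. Hence, with probability at least $1-Cm^{-2}$,
\begin{equation}\label{POLY}
|P|\ge\lambda_mm^{-4q}/q!=m^7\ell/q!\quad\text{on the selected window}.
\end{equation}
We condition on such a window, and denote by $t_0<\dots<t_{2^m}$ the times that delimit its cells.

\smallskip\emph{A martingale approximation.} Put $K_t=\langle e_m,Z_t-Z_{t_*}\rangle$. On $[t_k,t_{k+1}]$, let $\bar X$ solve \eqref{RED} with $b=0$ and $\bar X_{t_k}=X_{t_k}$. Define $\bar Y$ likewise. Block $l$ of $\bar X_t-e^{(t-t_k)A}X_{t_k}$ is $O(m\tau^{H-j+l})$. Since $\varphi$ is constant along the free flow, \eqref{PHASE} gives
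\begin{equation}\label{NOISE}
|\varphi(t,\bar X_t)-\pi_m(X_{t_k})|\le Cm\tau^H=Cm^{-6}\ell .
\end{equation}
The points $X_t$ and $\bar X_t$ have the same value of $s$, so \eqref{FEED} gives
\begin{equation}\label{BACK}
|\varphi(t,X_t)-\varphi(t,\bar X_t)|\le C\mathsf a\tau^2 .
\end{equation}
The same bounds hold for $Y$. Let $\chi_k(t)$ be the factor $\chi$ of \eqref{WAVE} along the clock, and put $w_k=\int\chi_k\,dt\asymp\tau$. Define
\[
\Delta_k=\mathsf a\int_{t_k}^{t_{k+1}}\chi_k(t)\Big[\cos\Big(\frac{\xi_k\varphi(t,\bar X_t)}\ell+\vartheta_k\Big)-\cos\Big(\frac{\xi_k\varphi(t,\bar Y_t)}\ell+\vartheta_k\Big)\Big]dt,
\qquad S_k=\sum_{l<k}\Delta_l .
\]
The paths $\bar X,\bar Y$ are determined by the earlier cells, and $\vartheta_k$ is uniform. Hence $(S_k)$ is a martingale, with $|\Delta_k|\le C\mathsf a\tau=C2^{-m/2}\varsigma$. By \eqref{BACK},
\begin{equation}\label{ERR}
|K_{t_k}-S_k|\le C2^m\mathsf a^2\tau^3/\ell=Cm^{4q+9}\tau\varsigma\le\lambda_m .
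\end{equation}
Using \eqref{NOISE} and averaging in $\vartheta_k$ and $\xi_k$, we find that the conditional variance of $\Delta_k$ is
\begin{equation}\label{VAR}
\mathsf a^2w_k^2\Big(1-\frac{\sin z_k}{z_k}+O(m^{-6})\Big),\qquad z_k:=\frac{\pi_m(Z_{t_k})}\ell .
\end{equation}

\emph{The phases stay apart.} By Doob's inequality, the event $E=\{\max_k|S_k|\le m\varsigma\}$ has probability at least $1-Cm^{-2}$. On $E$ we have $\sup|K|\le2m\varsigma$. During the window,
\[
\pi_m(Z_t)-P(t)=\int_{t_0}^t\pi_m(e^{(t-v)A}e_m)\,dK_v .
\]
This vanishes if $q=0$. If $q\ge1$, an integration by parts bounds it on $E$ by $Cm^{-8q}m\varsigma\le Cm^6\ell$. By \eqref{POLY}, we therefore have $|z_k|\ge m^6$ for all $k$ on $E$.

\smallskip\emph{Anti-concentration.} Let $\tilde\Delta_k=\Delta_k$ if $|z_k|\ge m^6$. Otherwise let $\tilde\Delta_k=\pm\mathsf aw_k$, with an independent fair sign. The sum $\tilde S$ of the $\tilde\Delta_k$ equals $S_{2^m}$ on $E$. The $\tilde\Delta_k$ are martingale differences. By \eqref{VAR}, their conditional variances are $\mathsf a^2w_k^2(1+O(m^{-6}))$, and the $w_k$ are deterministic.

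Following Lindeberg, replace them one at a time, from last to first, by independent centred Gaussians of variances $\mathsf a^2w_k^2$. Taylor's formula gives, for $\Psi\in C_b^3(\R)$,
\[
|\E\Psi(\tilde S/\varsigma)-\E\Psi(\mathcal G)|\le Cm^{-6}\|\Psi''\|_\infty+C2^{-m/2}\|\Psi'''\|_\infty ,
\]
where $\mathcal G$ is a centred Gaussian with variance comparable to one. Choose for $\Psi$ a bump of width comparable to $m^{-2}$. Since $\lambda_m+\lambda_{m-1}\le Cm^{-2}\varsigma$, we get
\[
\Q\big(|\langle e_m,Z_{t_*}\rangle+\tilde S|\le\lambda_m+\lambda_{m-1}\big)\le Cm^{-2}.
\]
The process $K$ is constant after the window, so \eqref{ERR} completes the proof.
\end{proof}

\subsection{Conclusion}
At the start of stage $M$ we have $|\langle e_{M+1},Z\rangle|=\lambda_M$. Choose $m_0$ so large that $C\sum_{m\ge m_0}m^{-2}\le1/2$, and apply Lemma \ref{STAGE} for $m=M,\dots,m_0$. For every $M$, the event
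\[
E_M=\Big\{\sup_{t\le1}|X^M_t-Y^M_t|\ge\lambda_{m_0-1}\Big\}
\]
then has $\Q\otimes\P$-probability at least $1/4$. By Fubini's theorem and the reverse Fatou lemma, some realization of $b$ satisfies $\limsup_M\P(E_M)\ge1/4$. We fix this realization, and a subsequence along which the upper limit is attained.

The laws of $(X^M,Y^M,W)$ are tight. Let $(X,Y,W)$ be a limit point along this subsequence. The increments of $W$ remain independent of the past of the triple. Moreover $b^M\to b$ uniformly, $b$ is bounded and continuous in $x$, and $\lambda_M\to0$. Hence $X$ and $Y$ both solve the equation with drift $Ax+b$, from $x^0$ and with the same Brownian motion. The set defining $E_M$ is closed, so $\sup_{t\le1}|X_t-Y_t|\ge\lambda_{m_0-1}$ with probability at least $1/4$. This proves (b).

If $i\le2$, then $H=j-1/2$ and $\gamma=\beta_j^\star>1/(2j-1)$. Weak well-posedness follows from the result of \cite{CM} recalled in Section 1.3. By Cherny's theorem \cite{Ch}, uniqueness in law and the existence of a strong solution together imply pathwise uniqueness. So (b) excludes a strong solution, and (c) follows.\qed

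\appendix
\section{Removing the smoothness: proofs of Theorem \ref{PDE} and Proposition \ref{KRY}}\label{APPA}
\textbf{Construction of solutions.} Let $\varrho_k$ be a smooth, compactly supported spatial mollifier at scale $1/k$. Let $f$ be Borel, with $f(\cdot,0)$ bounded and $[f]<\infty$. Let $u^k$ solve \eqref{SCAL} with data $F*\varrho_k$, $a*\varrho_k$ and $f*\varrho_k$. These coefficients satisfy \A{A$_\eps$} uniformly in $k$, because the sets $\mathcal E_i$ are convex.

By \eqref{AP1} and Lemma \ref{HOLD}, the gradients $Du^k$ are bounded and equicontinuous in $x$. Write the equation using
\[
a:D_1^2u=\operatorname{div}_{x_1}(aD_1u)-(\operatorname{div}_{x_1}a)\cdot D_1u .
\]
It shows that any fixed spatial mollification of $u^k$ or $Du^k$ is locally Lipschitz in time, uniformly in $k$. So $u^k$ and $Du^k$ are locally equicontinuous in $(t,x)$, and they converge locally uniformly along a subsequence. The same form of the equation shows that the limit $u$ solves \eqref{SCAL}. The bounds of Propositions \ref{APRIORI} and \ref{LOG} pass to the limit. Taking for $f$ the coordinates of $F$, using Lemma \ref{HOLD} and decreasing $T$, we obtain Theorem \ref{PDE}.

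\medskip\noindent\textbf{A commutator.} As in DiPerna and Lions \cite{DL}, we have $(\partial_t+L_t)(u*\varrho_k)=-f+\mathcal R_k$. Omitting the time variable,
\begin{align*}
\mathcal R_k(x)={}&f(x)-f*\varrho_k(x)+\int\varrho_k(x-y)\big(F(x)-F(y)\big)\cdot Du(y)\,dy\\
&-\frac12\int\operatorname{div}_{y_1}\big[\varrho_k(x-y)(a(x)-a(y))\big]\cdot\big(D_1u(y)-D_1u(x)\big)\,dy .
\end{align*}
The last term tends to zero uniformly, since $a$ is Lipschitz and $D_1u$ is uniformly continuous in $x$. Thus the $\mathcal R_k$ are uniformly bounded. They tend to zero at each $(t,x)$ such that $x$ is a Lebesgue point of $f(t,\cdot)$ and $F(t,\cdot)$.

\medskip\noindent\textbf{Proof of Proposition \ref{KRY}.} Let $h$ be smooth and compactly supported. Construct $u$ as above, with $f=h$ and with $F_1$ replaced by zero. All data are now continuous in $x$, so $\mathcal R_k\to0$ everywhere. Apply It\^o's formula to $(u*\varrho_k)(t,X_t)$ and let $k\to\infty$. This gives
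\[
\E\int_0^{\tau_R}h(t,X_t)\,dt=\E\Big[u(0,X_0)-u(\tau_R,X_{\tau_R})+\int_0^{\tau_R}(F_1\cdot D_1u)(t,X_t)\,dt\Big].
\]
By \eqref{AP2}, the right-hand side is at most $C_R\|h\|_{L^p}$. So the occupation measure has a density in $L^{p/(p-1)}$, and \eqref{KRYLOV} holds for all Borel $h\ge0$.

In particular, $(t,X_t)$ spends no time in a Lebesgue null set. We may therefore pass to the limit in It\^o's formula for $U*\varrho_k$ as well. We obtain $dU(t,X_t)=-F\,dt+D_1U\sigma\,dW_t$, which is the second assertion.\qed

\section{Proofs of the auxiliary lemmas}\label{APPB}
\begin{proof}[Proof of Lemma \ref{HOLD}]
By \eqref{HEAT}, $\|\partial_\rho\Gamma_\rho h\|_\infty\le C\rho^{\alpha-1}\|h\|_\alpha$, and integration gives the first bound. For a small increment $y$ in block $i\ge2$, take $\rho=|y|^{1/(2i-1)}$. Comparing $h$ with $\Gamma_\rho h$, we bound the increment of $h$ by
\[
C\big(\rho^\alpha+|y|\rho^{\alpha-(2i-1)}\big)\|h\|_\alpha\le C|y|^{\alpha/(2i-1)}\|h\|_\alpha .
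\]
For $y$ in the first block, the same comparison with $\rho=|y|$ gives $|h(x+y)+h(x-y)-2h(x)|\le C|y|^\alpha\|h\|_\alpha$. Large increments are controlled by $\|h\|_\infty$. The last assertion follows from the characterization of H\"older spaces by second differences.
\end{proof}

\begin{proof}[Proof of Lemma \ref{SUB}]
We may assume that $|\xi(0)|=1$ and that $\lambda$ is small. Then $|\xi|\ge C^{-1}$ and $|\dot\xi|\le C$ on $[0,1]$. Put $\lambda_k=\lambda^{3^{1-k}}$. At each time, $|\xi_k|>\lambda_k$ for some $k$. So the set to be estimated is covered by the sets
\[
O_k=\{s:|\xi_k(s)|\le\lambda_k,\ |\xi_{k+1}(s)|>\lambda_{k+1}\},\qquad 1\le k<n .
\]
Cut $[0,1]$ into intervals of length about $c\lambda_{k+1}$, with $c$ small. Suppose that one of them contains a point $s_0\in O_k$. The set $\{E^*\xi_{k+1}(s_0):E\in\mathcal E_k\}$ is compact and convex. Its distance to the origin is at least $c'\lambda_{k+1}$, where $c'>0$ depends only on $\mathcal E_k$. Hence there is a unit vector $e$ such that $\langle e,E^*\xi_{k+1}(s_0)\rangle\ge c'\lambda_{k+1}$ for all $E\in\mathcal E_k$.

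Now $\dot\xi_k=-E_s^*\xi_{k+1}$ with $E_s\in\mathcal E_k$. If $c$ is small enough, $\langle e,\xi_k\rangle$ therefore decreases at speed at least $c'\lambda_{k+1}/2$ on the whole interval. So the interval meets $O_k$ in measure at most $C\lambda_k/\lambda_{k+1}$. Summing over the intervals, we get $|O_k|\le C\lambda_k/\lambda_{k+1}^2=C\lambda_{k+1}\le C\lambda^{c_n}$.
\end{proof}

\end{document}
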